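\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\tn}[1]{|\mkern-2mu|\mkern-2mu|#1|\mkern-2mu|\mkern-2mu|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Quantum diffusion of the kicked rotor]{Quantum diffusion of the kicked rotor with a typical kick}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quantum kicked rotor with quadratic kinetic phases and a Diophantine Planck constant. For a prevalent $C^r$ kick potential, every sufficiently large kick strength $k$ and every quasi-momentum, we prove that the momentum follows the classical random walk for $k^c$ kicks, where $c>0$. In particular, the kinetic energy grows linearly with the predicted diffusion constant, and the momentum spreads over $k^{1+c/2}$ levels. For prevalent analytic kicks, we obtain the same behavior during $(\log k)^c$ kicks for most parameters. This establishes, for typical kicks, the diffusive stage observed by Casati, Chirikov, Izrailev and Ford.
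\end{abstract}
\maketitle

\section{Introduction and main results}

The kicked rotor is the basic model of quantum chaos. In 1979, Casati, Chirikov, Izrailev and Ford \cite{CCIF} found numerically that its evolution at large kick strength $k$ has two stages. At first, the momentum diffuses as it does for the classical standard map, with variance close to $k^2t/2$ after $t$ kicks. After a break time, the growth stops and the wave function stays localized. Chirikov, Izrailev and Shepelyansky \cite{CIS} predicted that the break time and the localization length are both of order $k^2$. Both stages have been seen in experiments with cold atoms \cite{Moore}; see \cite{BCGZ} for a recent review.

The mathematical literature has concentrated on localization and on resonances. This paper is about the first stage.

\medskip
\emph{Does a strongly kicked quantum rotor, without noise and with its true quadratic phases, diffuse over a long stretch of time?}
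\medskip

We prove that it does when the kick is typical. We fix a Diophantine number $\alpha$, which plays the role of the Planck constant, and study the Floquet operator
$$
U=e\left[-\tfrac{\alpha}{2}p^2-yp\right]\,e[-kV(x)],\qquad e[x]:=\exp(2\pi i x).
$$
For almost every $V\in C^r$ in the sense of prevalence, we show that a state of momentum zero evolves so that
$$
\langle p^2\rangle_t=k^2\left(t\int_0^1V'(x)^2\,dx+O(k^{-c})\right),\qquad 1\le t\le k^c,
$$
for all large $k$ and all $y$. We also identify the distribution of the momentum. The function $V$ is chosen once and depends neither on $k$ nor on time.

Two features make the question difficult. The classical map stretches phase space by a factor of order $k$ at each kick, so semiclassical propagation is lost after a bounded number of kicks. Moreover, the phases $\alpha n^2/2+yn$ contain only two parameters, so the methods developed for disordered systems have almost nothing to average over.

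Our results fall short of the full prediction in two ways. The exponent $c$ is small, while the conjectured one is $2$. Also, we do not treat any prescribed kick. In particular, we cover arbitrarily small perturbations of the cosine, but not the cosine itself. To our knowledge, diffusion over an unbounded number of kicks was not previously proved for any kick.

The closest earlier results come from three directions.

\begin{itemize}
\item Fishman, Grempel and Prange \cite{FGP} related the second stage to Anderson localization. Bourgain \cite{Bourgain} proved localization for small kicks and most parameters, and Shi and Wen \cite{SW} recently treated all couplings in the nearest-neighbor version of the model of \cite{FGP}. The known lower bounds on the energy come from resonances: the motion is typically ballistic for rational $\alpha$ \cite{IS}, and has almost ballistic episodes for suitable Liouville $\alpha$ \cite{CG,DF}. The diffusive stage has been derived by non-rigorous field theory; see \cite{TA}.

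\item Quantum diffusion has been proved when every site or bond carries independent disorder. We mention \cite{ESY,BDH} for random Schr\"odinger operators and \cite{EK,YY} for band matrices. In the momentum basis, $U$ is essentially a band matrix of width $k$, and Corollary \ref{cor:main} (ii) is modeled on the delocalization bound of Erd\H os and Knowles \cite{EK}.

\item Averaging over small perturbations of the Hamiltonian was used by Eswarathasan and Rivi\`ere \cite{ER} and by Ingremeau and Vogel \cite{IV} to study propagation in negative curvature on logarithmic time scales. As in \cite{IV}, the perturbation we exploit at a given $k$ changes the quantum phases but hardly changes the force.
\end{itemize}

\subsection{The model}
Let $\T=\R/\Z$, and let $\|x\|_\T$ be the distance from $x$ to $\Z$. The functions $u_n(x)=e[nx]$, $n\in\Z$, form an orthonormal basis of $L^2(\T)$, and the momentum operator is given by $pu_n=nu_n$. We identify functions with multiplication operators. Throughout, $\alpha$ is a fixed real number such that, for some $\gamma>0$ and $\tau\ge1$,
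\begin{equation}\label{eq:dio}
\|m\alpha\|_\T\ge\gamma m^{-\tau},\qquad \forall m\ge1.
\end{equation}
Lebesgue almost every $\alpha$ has this property.

\begin{defn}[Kicked rotor]
Given a real $V\in C^2(\T)$, a kick strength $k>0$ and $y\in\T$, we set
$$
U:=D\,e[-kV],\qquad D:=e\left[-\tfrac\alpha2p^2-yp\right].
$$
We write $X_t$ for the momentum after $t$ kicks, that is, for a random variable which equals $n$ with probability $|\langle u_n,U^tu_0\rangle|^2$.
\end{defn}

The model of \cite{CCIF} has $y=0$ and $V(x)=\cos(2\pi x)/(2\pi)$. The parameter $y$ is the quasi-momentum. Displaying it as a subscript, we have
\begin{equation}\label{eq:cov}
e[-nx]\,U_y\,e[nx]=e[-\alpha n^2/2-yn]\,U_{y+n\alpha}.
\end{equation}
Hence a statement about all $y$ covers every initial momentum.

The classical prediction is that $X_t/k$ behaves like a sum of $t$ independent copies of $-V'(x)$, with $x$ uniform on $\T$.

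\begin{defn}[Diffusive behavior]
Let $\sigma^2:=\int_\T(V')^2$. We call $U$ \emph{$T$-diffusive} if, for all integers $1\le t\le T$ and all real $|\lambda|\le T$,
$$
\left|\frac{\E X_t^2}{k^2}-\sigma^2t\right|\le\frac1T,\qquad
\left|\E\, e\!\left[\frac{\lambda X_t}{k}\right]-\left(\int_\T e[-\lambda V']\right)^{t}\right|\le\frac1T.
$$
\end{defn}

This property becomes stronger as $T$ increases. To say what a typical kick is, we use the notion of Hunt, Sauer and Yorke \cite{HSY}.

\begin{defn}[Prevalence]
A Borel subset $\mathcal G$ of a Banach space is \emph{prevalent} if there is a random element $v$ with compactly supported law such that, for every $V_*$ in the space, $V_*+v\in\mathcal G$ almost surely.
\end{defn}

Prevalent sets are dense and are stable under countable intersections. In finite dimensions, they are the sets of full Lebesgue measure.

\subsection{Main results}

\begin{thm}[Main result for $C^r$ kicks]\label{thm:smooth}
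Let $r\ge2$ be an integer. There is $c=c(r,\tau)>0$ with the following property. For every $V$ in a prevalent subset of $C^r(\T;\R)$, there is $k_0$ such that $U$ is $k^c$-diffusive for all $k\ge k_0$ and all $y\in\T$.
\end{thm}

For $h>0$, let $\mathcal A_h$ be the space of real functions on $\T$ that extend holomorphically to $|\operatorname{Im}x|<h$ and continuously to the closure, with the supremum norm on that strip.

\begin{thm}[Main result for analytic kicks]\label{thm:analytic}
Let $h>0$. There is $c=c(\tau)>0$ with the following property. For every $V$ in a prevalent subset of $\mathcal A_h$ and all sufficiently large integers $j$, the operator $U$ is $(\log k)^c$-diffusive for all $(k,y)\in[2^j,2^{j+1}]\times\T$ outside a set of relative measure at most $1/j$.
\end{thm}

One kick couples about $k$ momentum levels. The second part of the next corollary says that few eigenfunctions can be localized even on a polynomially larger scale.

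\begin{cor}\label{cor:main}
Let $V$ be non-constant and satisfy the conclusion of Theorem \ref{thm:smooth}. The following statements hold uniformly in $y$.
\begin{enumerate}[label=(\roman*)]
\item If $k,t\to\infty$ with $t\le k^c$, then $X_t/(k\sigma\sqrt t)$ converges in distribution to a standard Gaussian.
\item Let $k$ be large and let $\Lambda\subset\Z$ be an interval with $|\Lambda|\le k^{1+c/4}$. An orthonormal family of eigenfunctions of $U$, each having at least $9/10$ of its squared norm on momenta in $\Lambda$, has at most $C_Vk^{-c/4}|\Lambda|$ members.
\end{enumerate}
\end{cor}

\begin{proof}
Since $\int V'=0$, we have $\int e[-\lambda V']=1-2\pi^2\sigma^2\lambda^2+O(|\lambda|^3)$. Thus (i) follows from L\'evy's continuity theorem.

For (ii), we use Esseen's inequality \cite{Esseen}: a random variable $Y$ lies in a given interval of length $b$ with probability at most $Cb\int_{|\lambda|\le1/b}|\E e[\lambda Y]|\,d\lambda$. We take $t=\lfloor k^c\rfloor$, $Y=X_t/k$ and $b=k^{c/4}$, and obtain the bound $C_V(bt^{-1/2}+k^{-c})$. Let $\Pi$ be the projection onto the momenta in $\Lambda$. By \eqref{eq:cov}, the Hilbert--Schmidt norm satisfies
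$$
\|\Pi U^t\Pi\|_2^2=\sum_{n\in\Lambda}\|\Pi U^tu_n\|^2\le C_Vk^{-c/4}|\Lambda|.
$$
Each member $\psi$ of the family has $|\langle\psi,\Pi U^t\Pi\psi\rangle|\ge1-2/\sqrt{10}>1/3$. So there are at most $9\|\Pi U^t\Pi\|_2^2$ members.
\end{proof}

\subsection{Outline of the proof}
We cut the circle into $J$ short arcs. A small perturbation of $V$ multiplies the kick by an independent phase on each arc. The same phases are used at every kick, so the quantities of interest are long words in one random operator and in deterministic ones. The Diophantine condition ensures that $D$ has small norm between any two arcs.

Averaging over the phases forces the forward and backward paths to visit every arc equally often. For words of fixed length in matrices with small entries, expansions of this kind lead to asymptotic freeness \cite{TCSV,AF}. Our words have polynomial length, and their entries are non-commuting operators. We therefore replace the expansion by a flow. Each phase starts at the center of the unit disc and moves toward the boundary by hyperbolic Brownian motion. Its distance to the boundary decays exponentially, while a suitable norm of the word grows at most exponentially. The resulting loss is polynomial in the length of the word.

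The use of a flow with a Gronwall estimate is familiar from local laws for random matrices \cite{vSW,YY}. Brownian motion in the hyperbolic disc, as a model for a reflection coefficient, goes back to \cite{GV}. The row and column norms below are those of the non-commutative Khintchine inequality \cite{LP}.

\medskip
\noindent\textbf{Notation.} We write $\|\cdot\|$ for Hilbert space and operator norms, and $\|\cdot\|_q$ with $q<\infty$ for Schatten norms. The $C^r$ norm is the largest supremum norm of a derivative of order at most $r$. The letter $C$ denotes constants that may vary between occurrences. They are absolute in Sections \ref{sec:corr}--\ref{sec:factor}, unless a subscript says otherwise.

\section{Representation of the momentum by correlation functions}\label{sec:corr}

This section reduces diffusive behavior to the factorization of finitely many time-ordered correlation functions.

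\begin{defn}[Correlation functions]
A \emph{test sequence} of length $T$ is a list $f=(f_0,\dots,f_{T-1})$ of $C^1$ functions on $\T$ with $|f_s|\le1$ and $|f_s'|\le T$. We write $\mathbf 1=(1,\dots,1)$. Given $n\in\Z$, we set
$$
\phi^f_s:=Uf_{s-1}\cdots Uf_0\,u_n,\qquad
\mathcal C_n(f):=\langle\phi_T^{\mathbf 1},\phi_T^f\rangle,\qquad
\Delta_n(f):=\Big|\mathcal C_n(f)-\prod_{s=0}^{T-1}\int_\T f_s\Big|.
$$
\end{defn}

In terms of the evolved observables $g^{(s)}:=U^{-s}gU^s$, we have
$$
\mathcal C_n(f)=\big\langle u_n,f_{T-1}^{(T-1)}\cdots f_0^{(0)}u_n\big\rangle.
$$
We record a bound for later use. Suppose that $|n|$, $T$ and $\|(e[-kV])'\|_\infty$ are at most $N$. Since $D$ commutes with differentiation, the product rule gives
\begin{equation}\label{eq:H1}
\|(\phi_s^f)'\|\le2\pi N+s(N+T)\le9TN,\qquad 0\le s\le T.
\end{equation}

\begin{prop}[Reduction to correlation functions]\label{prop:reduction}
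Let $\Gamma\ge1$ and let the integer $T$ be sufficiently large in terms of $\Gamma$. For every real $V_0$ with $\|V_0\|_{C^2}\le\Gamma$, there is a family $\mathcal F$ of at most $T^5$ test sequences of length $T$, depending only on $V_0,\Gamma,T$, such that the following holds. If
$$
\|V\|_{C^2}\le\Gamma,\qquad \|V'-V_0'\|_\infty\le T^{-4},\qquad k\ge T^4,\qquad \max_{f\in\mathcal F}\Delta_0(f)\le2T^{-3},
$$
then $U$ is $T^{1/2}$-diffusive.
\end{prop}

\begin{proof}
Let $t,|\lambda|\le T^{1/2}$. From $U^{-1}pU=p-kV'$ and $pu_0=0$, we get
$$
k^{-2}\,\E X_t^2=\sum_{s,s'=0}^{t-1}\big\langle u_0,(V')^{(s')}(V')^{(s)}u_0\big\rangle.
$$
Replacing $V'$ by $V_0'$ changes each term by at most $2\Gamma T^{-4}$. Put $g=V_0'/\Gamma$, so that $\int g=0$. A term with $s<s'$ then equals $\Gamma^2\mathcal C_0(f)$, where $f_s=f_{s'}=g$ and all other entries of $f$ are $1$. The terms with $s>s'$ are their complex conjugates. For $s=s'$, we take $f_s=g^2$. We put these sequences into $\mathcal F$ and obtain
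$$
|k^{-2}\,\E X_t^2-\sigma^2t|\le C\Gamma^2t^2T^{-3}\le T^{-1/2}.
$$

The operator $e[\lambda p/k]$ is the translation by $\lambda/k$. It commutes with $D$ and fixes $u_0$. Therefore
$$
\E\,e[\lambda X_t/k]=\langle U^tu_0,(Ug_\lambda)^tu_0\rangle,\qquad
g_\lambda(x):=e\big[-k\big(V(x+\lambda/k)-V(x)\big)\big].
$$
Choose $\lambda'\in T^{-3}\Z$ with $|\lambda'|\le T^{1/2}$ and $|\lambda-\lambda'|\le T^{-3}$. By Taylor's formula, $g_\lambda$ and $e[-\lambda V']$ are both uniformly within $C\Gamma T^{-3}$ of $e[-\lambda'V_0']$. We add to $\mathcal F$ the sequences whose first $t$ entries are $e[-\lambda'V_0']$ and whose other entries are $1$. They are test sequences because $2\pi\Gamma T^{1/2}\le T$, and there are at most $3T^4$ of them. The error in the characteristic function is then at most $C\Gamma tT^{-3}\le T^{-1/2}$.
\end{proof}

\section{Quantitative control of long words}\label{sec:words}

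This section contains the main estimate, which does not refer to the rotor. Let $H$ and $H_0$ be separable Hilbert spaces, and let $P_1,\dots,P_J$ be orthogonal projections on $H$ with sum $1$. For $z$ in the closed unit polydisc of $\mathbb C^J$, we put
$$
\Phi(z):=\sum_{a=1}^Jz_aP_a.
$$
The \emph{blocks} of an operator $A$ on $H$ are the operators $P_aAP_b$. We regard $H_0$ as a single block, so the blocks of $A:H_0\to H$ are the $P_aA$, and those of $A:H\to H_0$ are the $AP_b$.

\begin{defn}[Admissible words]\label{def:word}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item A contraction $A$ is \emph{$(\eps,M)$-flat} if all its blocks have norm at most $\eps$ and $\|A\|_2^2\le M$.
\item A contraction on $H$ is \emph{sparse} if its diagonal blocks vanish and each block row and block column has at most four non-zero blocks.
\item A \emph{word} of length $l\ge2$ is a product
$$
Z(z)=A_l\Phi_{l-1}(z)A_{l-1}\cdots\Phi_1(z)A_1,
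$$
where each $\Phi_j$ is either $\Phi$ or $\Phi^*$, where $A_1:H_0\to H$ and $A_l:H\to H_0$, and where the other letters $A_j$ act on $H$. The word is \emph{$(\eps,M)$-admissible} if all its letters are $(\eps,M)$-flat, except possibly one sparse letter.
\end{enumerate}
\end{defn}

\begin{thm}[Long words are small]\label{thm:words}
For every even $q\ge4$, there is $C_q$ such that the following holds. Let $Z$ be an $(\eps,M)$-admissible word of length $l$, let $(\psi_n)$ be an orthonormal family in $H_0$, and let $\xi_1,\dots,\xi_J$ be independent and uniform on the unit circle. Then, for $0<\delta<1$,
$$
\sum_n\P\big(|\langle\psi_n,Z(\xi)\psi_n\rangle|>\delta\big)\le(2l/\delta)^{C_q}M\eps^{q-2}.
$$
\end{thm}

\subsection{Linearization}
Let $\mathcal K=H_0\oplus H\oplus\dots\oplus H\oplus H_0$, with summands numbered $0,\dots,l$. Let $A$ be the contraction on $\mathcal K$ that maps summand $j-1$ to summand $j$ by $A_j$, and vanishes on summand $l$. Let $B$ be the part of $A$ that comes from the sparse letter, with $B=0$ if there is none. Let $\Xi(z)$ act as $\Phi_j(z)$ on summand $j$ for $0<j<l$, and as zero on the two outer summands.

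We write $Q_0$ for the projection onto the two outer summands. For $1\le a\le J$, we let $Q_a$ act as $P_a$ on every inner summand and as zero on the outer ones. For an operator $X$ on $\mathcal K$, we set
$$
X_{ab}:=Q_aXQ_b,\qquad \tn{X}:=\Big(\sum_{a,b=0}^J\|X_{ab}\|_q^q\Big)^{1/q}.
$$
The operator $B$ is sparse with respect to these blocks. Moreover,
\begin{equation}\label{eq:BB}
BXB=0\qquad\text{whenever $X$ preserves each summand of $\mathcal K$.}
\end{equation}

Put $w_a=(1-|z_a|^2)^{1/2}$ for $a\ge1$, and $w_0=1$. We define
$$
w:=\sum_{a=0}^Jw_aQ_a,\qquad G:=(1-A\Xi)^{-1}A,\qquad S:=wGw,\qquad R:=S-wBw.
$$
Since $A\Xi$ is nilpotent, $G=\sum_{j<l}(A\Xi)^jA$ is a polynomial in $z,\bar z$. The entry of $R_{00}$ from summand $0$ to summand $l$ is $Z(z)$. By \eqref{eq:BB}, every term of $G-B$ contains a flat letter, so $R$ is Hilbert--Schmidt. We will follow the function
$$
F(z):=\tn{R(z)}^q=\sum_{a,b}w_a^qw_b^q\,\|(G-B)_{ab}\|_q^q,
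$$
which is a polynomial in $z,\bar z$ because $q$ is even. As $R(0)=A-B$, the number $F(0)$ is the sum of $\|\cdot\|_q^q$ over all blocks of all flat letters. Hence
\begin{equation}\label{eq:F0}
\|Z(z)\|_q^q\le F(z),\qquad F(0)\le lM\eps^{q-2}.
\end{equation}

The proof of Theorem \ref{thm:words} uses two lemmas. Their bounds do not depend on $l$ or $J$.

\begin{lm}\label{lm:bounded}
We have $\|S\|\le2$ and $\|R\|\le3$.
\end{lm}

\begin{lm}\label{lm:lyap}
Let $\mathcal L:=\sum_{a=1}^Jw_a^4\,\nabla_a^2$, where $\nabla_a^2$ is the Euclidean Laplacian in $z_a$. There is $C_q'$ such that $\mathcal LF\le C_q'F$ on the open polydisc.
\end{lm}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:words}]
Let $z(s)$ solve $dz_a=\sqrt2\,(1-|z_a|^2)\,d\beta_a$ with $z(0)=0$, where the $\beta_a$ are independent planar Brownian motions. Its generator is $\mathcal L$. Up to a constant time change, the coordinates are independent hyperbolic Brownian motions, and they stay in the open disc. It\^o's formula, Lemma \ref{lm:lyap}, Gronwall's inequality and \eqref{eq:F0} give
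\begin{equation}\label{eq:growth}
\E\|Z(z(s))\|_q^q\le e^{C_q's}\,lM\eps^{q-2}.
\end{equation}
A direct computation gives $\mathcal Lw_a=-(1+w_a^2)w_a\le-w_a$. Thus $e^sw_a(z(s))$ is a positive local supermartingale, and $\E w_a(z(s))\le e^{-s}$.

Fix $s>0$. By rotation invariance, $z(s)$ has the law of $\rho\xi=(\rho_a\xi_a)_a$, where the radii $\rho$ are independent of $\xi$. Since $(1-\rho_a)^2\le(1-\rho_a^2)^{1/2}$, we have $\E(1-\rho_a)^2\le e^{-s}$. For a unit vector $\psi\in H_0$, telescoping yields
$$
\|Z(\xi)\psi-Z(\rho\xi)\psi\|\le\sum_{j=1}^{l-1}\Big(\sum_a(1-\rho_a)^2\|P_a\phi_j\|^2\Big)^{1/2},
$$
where $\phi_j=A_j\Phi_{j-1}(\xi)\cdots\Phi_1(\xi)A_1\psi$ has norm at most $1$ and does not depend on $\rho$. Averaging over $\rho$, we find for every $\xi$ that
$$
\|Z(\xi)-\tilde Z(\xi)\|\le le^{-s/2},\qquad \tilde Z(\xi):=\E_\rho Z(\rho\xi).
$$
We choose $s$ so that $le^{-s/2}=\delta/2$. By Markov's and Jensen's inequalities and \eqref{eq:growth}, the sum in the theorem is at most
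$$
(2/\delta)^q\,\E\sum_n|\langle\psi_n,\tilde Z\psi_n\rangle|^q
\le(2/\delta)^q\,\E\|\tilde Z\|_q^q
\le(2/\delta)^q(2l/\delta)^{2C_q'}\,lM\eps^{q-2}.
$$
This is the claim with $C_q=2C_q'+q$.
\end{proof}

\subsection{Proof of Lemma \ref{lm:bounded}}
Let $\phi\in\mathcal K$ and $\psi=Gw\phi$. Then $\psi=A(\Xi\psi+w\phi)$, and so $\|\psi\|\le\|\Xi\psi+w\phi\|$. The operator $\Xi$ is normal, commutes with $w$, and satisfies $\Xi^*\Xi+w^2=1$. Therefore
$$
\|\Xi\psi+w\phi\|^2+\|w\psi-\Xi^*\phi\|^2=\|\phi\|^2+\|\psi\|^2.
$$
It follows that $\|w\psi-\Xi^*\phi\|\le\|\phi\|$, which means $\|S-\Xi^*\|\le1$. Since $\Xi$ and $wBw$ are contractions, the lemma follows. \qed

\subsection{Proof of Lemma \ref{lm:lyap}}
Let $x_\nu$, $1\le\nu\le2J$, be the real and imaginary parts of the $z_a$, and let $a=a(\nu)$ be the index to which $x_\nu$ belongs. The operator $E_\nu:=\partial_\nu\Xi$ is a constant contraction. It preserves each summand of $\mathcal K$ and satisfies $E_\nu=Q_aE_\nu Q_a$. We have
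$$
\partial_\nu G=GE_\nu G,\qquad w_a^2\partial_\nu w=-x_\nu Q_aw,\qquad w_a^4\partial_\nu^2w=-(w_a^2+x_\nu^2)Q_aw.
$$
Using $w_a^2E_\nu=wE_\nu w$, we obtain for $R_\nu:=w_a^2\partial_\nu R$ and $R_{\nu\nu}:=w_a^4\partial_\nu^2R$ the formulas
\begin{align}
R_\nu&=SE_\nu S-x_\nu(Q_aR+RQ_a),\label{eq:first}\\
R_{\nu\nu}&=2SE_\nu SE_\nu S-2x_\nu(Q_aSE_\nu S+SE_\nu SQ_a)\label{eq:second}\\
&\qquad-(w_a^2+x_\nu^2)(Q_aR+RQ_a)+2x_\nu^2Q_aRQ_a.\notag
\end{align}

For a family $(Y_\nu)$ of operators on $\mathcal K$, we define
\begin{equation}\label{eq:col}
\col(Y_\nu):=\Big(\sum_{a,b}\Big\|\sum_\nu\big((Y_\nu)_{ab}\big)^*(Y_\nu)_{ab}\Big\|_{q/2}^{q/2}\Big)^{1/q},\qquad \row(Y_\nu):=\col(Y_\nu^*).
\end{equation}
These are norms, since the $(a,b)$ term is the $q$-th power of the Schatten norm of the column with entries $(Y_\nu)_{ab}$. We apply the chain rule and Lemma \ref{lm:hessian} to each block of $R$, and then H\"older's inequality to the sum over the blocks. This gives
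$$
\mathcal LF\le q\tn{R}^{q-1}\,\tn{{\textstyle\sum_\nu}R_{\nu\nu}}+q^2\tn{R}^{q-2}\big(\col(R_\nu)^2+\row(R_\nu)^2\big).
$$
It remains to bound $\tn{\sum_\nu R_{\nu\nu}}$, $\col(R_\nu)$ and $\row(R_\nu)$ by $C\tn R$.

\medskip
\textit{Step 1: The second derivatives.} The diagonal blocks of $B$ vanish, so $S_{aa}=R_{aa}$. Hence the sum over $\nu$ of the first line of \eqref{eq:second} equals $2S\Omega_1S-2\Omega_2S-2S\Omega_3$, where
$$
\Omega_1=\sum_\nu E_\nu RE_\nu,\qquad\Omega_2=\sum_\nu x_\nu Q_{a(\nu)}RE_\nu,\qquad\Omega_3=\sum_\nu x_\nu E_\nu RQ_{a(\nu)}.
$$
These operators are block diagonal, and each block receives two terms. Thus $\|\Omega_i\|_q\le2\tn R$. By Lemma \ref{lm:blocks} (i) and Lemma \ref{lm:bounded}, the first line contributes at most $C\tn R$. The sum over $\nu$ of the second line multiplies each block of $R$ by a scalar of size at most $C$. So it contributes at most $C\tn R$ as well.

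\medskip
\textit{Step 2: The first derivatives.} Let $\tilde B=wBw$, which is a sparse contraction. By \eqref{eq:BB}, we have $\tilde BE_\nu\tilde B=0$, and therefore
$$
SE_\nu S=RE_\nu R+\tilde BE_\nu R+RE_\nu\tilde B.
$$
Lemma \ref{lm:blocks} (ii) and Lemma \ref{lm:bounded} bound both norms of the family $(RE_\nu R)$ by $3\sqrt2\,\tn R$. Lemma \ref{lm:blocks} (iii) bounds both norms of the other two families by $8\tn R$. It also applies to the remaining two terms of \eqref{eq:first}, with $X=1$ and with $x_\nu Q_a$ in the role of $E_\nu$. This completes the proof of Lemma \ref{lm:lyap}. \qed

\section{Factorization of the correlation functions}\label{sec:factor}

We now apply Theorem \ref{thm:words} to the rotor at a single value of $k$. The arithmetic of $\alpha$ enters through the following condition.

\begin{defn}[Non-resonant scales]
A pair of integers $J\ge L\ge2$ is \emph{non-resonant} if $\|m\alpha\|_\T\ge2/J$ for all $m$ in the set
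$$
\mathcal S:=\{\pm1,\pm2,\dots,\pm L\}\cup\{\pm J,\pm2J,\dots,\pm LJ\}.
$$
\end{defn}

Given such a pair, we let $P_a$ be multiplication by the indicator of the arc $I_a=[\frac{a-1}J,\frac aJ)$ on $H=L^2(\T)$. Then $\Phi(\xi)$ is a step function. A smooth function can approximate it only away from the jumps, so we introduce the margin
$$
\mathcal M:=\{x\in\T:\|Jx\|_\T\le1/(2L)\}.
$$

\begin{prop}[Factorization at one scale]\label{prop:scale}
For every $\kappa\ge1$, there is $0<c_\kappa\le1/100$ such that the following holds for all $L$ that are sufficiently large in terms of $\kappa$. Let $(L,J)$ be non-resonant, let $N\ge J$ be an integer, and put $T=\lfloor L^{c_\kappa}\rfloor$. Suppose that $V$ is random and that $e[-kV]=W\Theta$, where $W$ is a deterministic function of modulus one. Assume that
\begin{enumerate}[label=(\alph*)]
\item $\|(W\Theta)'\|_\infty\le N$;
\item $|\Theta-\Phi(\xi)|\le1/L$ outside $\mathcal M$, where the random vector of phases $\xi$ has density at most $3$ with respect to the uniform distribution.
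\end{enumerate}
Then, for every $y$ and every deterministic test sequence $f$ of length $T$,
$$
\sum_{|n|\le N}\P\big(\Delta_n(f)>T^{-3}\big)\le NL^{-\kappa}.
$$
\end{prop}

\subsection{The blocks of the free evolution}
Let $K_L(x)=\sum_{|m|<L}(1-|m|/L)e[mx]$ be the Fej\'er kernel, and put $\vartheta=3K_L/L$. Since $K_L(x)=\sin^2(\pi Lx)/(L\sin^2\pi x)$, we have
\begin{equation}\label{eq:fejer}
\vartheta\ge1_{\{\|x\|_\T\le1/(2L)\}},\qquad\hat\vartheta(0)=3/L,\qquad\sum_m|\hat\vartheta(m)|=3.
\end{equation}
To obtain Hilbert--Schmidt operators, we let $\chi$ be the average of the translations by $x\in[-\eta,\eta]$, where $\eta=1/(NL)$. This is a self-adjoint contraction which commutes with $D$ and satisfies
\begin{equation}\label{eq:chi}
\|\chi\|_2^2=NL/2,\qquad\|(1-\chi)\phi\|\le\eta\|\phi'\|.
\end{equation}

\begin{lm}\label{lm:letters}
Let $H_0$ be spanned by the $u_n$ with $|n|\le N$ and $n$ in a fixed residue class modulo $L$. Let $\iota:H_0\to H$ be the inclusion.
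\begin{enumerate}[label=(\roman*)]
\item For $m\in\mathcal S$, the operator $B_m:=\chi D^*e[mx]D\chi$ is sparse.
\item The operators $D\chi$ and $\iota$ are $(\sqrt{3/L},NL)$-flat.
\end{enumerate}
\end{lm}

\begin{proof}
By testing on the basis $(u_n)$, one checks that
$$
(D^*e[mx]D\phi)(x)=e[\alpha m^2/2+ym+mx]\,\phi(x+m\alpha).
$$
If $\phi$ is supported in $I_b$, then $B_m\phi$ is therefore supported in $I_b-m\alpha+[-2\eta,2\eta]$. Since $2\eta\le1/J$, this set meets at most four arcs. Since $\|m\alpha\|_\T\ge2/J$, it does not meet $I_b$. The same holds for $B_m^*=B_{-m}$, which proves (i).

Let $\vartheta_a$ be the translate of $\vartheta$ to the midpoint of $I_a$. Then $P_a\le\vartheta_a$, because $J\ge L$. We expand $\vartheta_a$ in its Fourier series. By (i), only the constant term survives in
$$
\|P_aD\chi P_b\|^2\le\|P_b\chi D^*\vartheta_aD\chi P_b\|\le3/L.
$$
Since $\vartheta_a$ has degree less than $L$, we also have $\|P_a\iota\|^2\le\|\iota^*\vartheta_a\iota\|=3/L$. The Hilbert--Schmidt bounds follow from \eqref{eq:chi} and $\dim H_0\le2N/L+1$.
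\end{proof}

\subsection{Proof of Proposition \ref{prop:scale}}
For $g\in\{f,\mathbf 1\}$, we compare $\phi_s^g$ with
$$
\tilde\phi_s^g:=\Psi_s^gu_n,\qquad\Psi_s^g:=\big(D\chi\Phi(\xi)Wg_{s-1}\big)\cdots\big(D\chi\Phi(\xi)Wg_0\big).
$$
We put $\delta=T^{-12}$, and note that $1/L\le\delta$.

\medskip
\textit{Step 1: The good event.} We call $n$ good if
\begin{equation}\label{eq:good}
|\langle\tilde\phi_s^{g'},e[mx]\tilde\phi_s^g\rangle|\le\delta\qquad\text{for all }0\le s<T,\quad g,g'\in\{f,\mathbf 1\},\quad m\in\mathcal S.
\end{equation}
For $s=0$, the left side is zero. For $s\ge1$, the inner product is a diagonal entry of $\iota^*(\Psi_s^{g'})^*e[mx]\Psi_s^g\iota$, where $\iota$ belongs to the residue class of $n$. This is a word of length $2s+1\le2T$. Its middle letter is $B_m$. Each other letter, or its adjoint, is $\iota$ or $D\chi$ multiplied on the left by a function bounded by $1$. Such functions commute with the $P_a$, so the word is $(\sqrt{3/L},NL)$-admissible by Lemma \ref{lm:letters}.

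Counting the residue classes as well, we have at most $16TL^2$ words. Theorem \ref{thm:words} and the density bound in (b) give
$$
\sum_{|n|\le N}\P(n\text{ is not good})\le48TL^2\,(4T^{13})^{C_q}\,NL\,(3/L)^{q/2-1}.
$$
We choose an even $q$ with $q/2-1\ge\kappa+5$, and then $c_\kappa=\min\{1/100,1/(13C_q+1)\}$. For large $L$, the right side is at most $NL^{-\kappa}$. It remains to show that $\Delta_n(f)\le T^{-3}$ when $n$ is good.

\medskip
\textit{Step 2: Comparison of the evolutions.} By \eqref{eq:fejer}, we have $1_{\mathcal M}(x)\le\vartheta(Jx)$. The non-zero frequencies of this majorant lie in $\mathcal S$. So \eqref{eq:good} implies
$$
\|1_{\mathcal M}\tilde\phi_s^g\|^2\le3/L+3\delta\le6\delta,\qquad0\le s<T.
$$
Let $\bar\phi_s^g=(\chi Ug_{s-1})\cdots(\chi Ug_0)u_n$, and note that $\chi U=D\chi\Theta W$. We telescope twice. By \eqref{eq:H1} and \eqref{eq:chi},
$$
\|\phi_s^g-\bar\phi_s^g\|\le\sum_{i=1}^s\|(1-\chi)\phi_i^g\|\le9T^2/L.
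$$
By (b),
$$
\|\bar\phi_s^g-\tilde\phi_s^g\|\le\sum_{i=0}^{s-1}\|(\Theta-\Phi(\xi))\tilde\phi_i^g\|\le T\big(1/L+2\sqrt{6\delta}\big).
$$
Together, these bounds give $\|\phi_s^g-\tilde\phi_s^g\|\le CT^{-5}$.

\medskip
\textit{Step 3: Factorization.} Let $b_s=\langle\phi_s^{\mathbf 1},\phi_s^f\rangle$, so that $b_0=1$ and $b_T=\mathcal C_n(f)$. Write $f_s^\circ=f_s-\int f_s$. Since $U$ is unitary, Step 2 yields
$$
b_{s+1}-b_s\int f_s=\langle\phi_s^{\mathbf 1},f_s^\circ\phi_s^f\rangle=\langle\tilde\phi_s^{\mathbf 1},f_s^\circ\tilde\phi_s^f\rangle+O(T^{-5}).
$$
The bound $|f_s'|\le T$ and the Cauchy--Schwarz inequality give $\sum_{m\ne0}|\hat f_s(m)|\le T$ and $\sum_{|m|>L}|\hat f_s(m)|\le TL^{-1/2}$. By \eqref{eq:good}, the last inner product has modulus at most $T\delta+TL^{-1/2}\le2T^{-5}$. Iterating over $s$, we conclude that $\Delta_n(f)\le CT^{-4}\le T^{-3}$. \qed

\section{Verifying the hypotheses for prevalent kicks}\label{sec:prev}

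It remains to find non-resonant scales and a single random perturbation that satisfies assumption (b) for all large $k$. In this section, constants may depend on $\alpha$, $r$, $h$ and the function $V_*$ below.

\subsection{Non-resonant scales}

\begin{lm}\label{lm:arith}
Let $\zeta=(\tau+2)^2$. For every sufficiently large $L$, there is $J\le L^\zeta$ such that $(L,J)$ is non-resonant.
\end{lm}

\begin{proof}
Let $Q=\lceil L^{\tau+2}\rceil$. By Dirichlet's theorem, there is $1\le n\le Q$ with $\mu:=\|n\alpha\|_\T\le1/Q$. By \eqref{eq:dio}, $\mu\ge\gamma Q^{-\tau}$. We set $J=n\lfloor1/(2L\mu)\rfloor$. For large $L$,
$$
L\le L^{\tau+1}/4\le J\le Q^{\tau+1}/\gamma\le L^\zeta.
$$
Moreover, $\|J\alpha\|_\T=\mu\lfloor1/(2L\mu)\rfloor\in[\frac1{4L},\frac1{2L}]$. For $1\le m\le L$, we thus have $\|mJ\alpha\|_\T=m\|J\alpha\|_\T\ge1/(4L)$, and also $\|m\alpha\|_\T\ge\gamma L^{-\tau}$. Both bounds exceed $8L^{-\tau-1}\ge2/J$ when $L$ is large.
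\end{proof}

\subsection{The random perturbation}
We define
$$
\begin{aligned}
L_j&=\lfloor2^{\theta j}\rfloor,&\theta&=1/(10\zeta r),&&\text{in the space }C^r,\\
L_j&=\lfloor j^\theta\rfloor,&\theta&=1/(10\zeta),&&\text{in the space }\mathcal A_h.
\end{aligned}
$$
For $j\ge j_0$ with $j_0$ large, let $J_j$ be given by Lemma \ref{lm:arith}, and let $I_{j,a}$ be the corresponding arcs. Let $\omega_{j,a}$ be independent and uniform on $[0,1]$. We set
$$
v:=\sum_{j\ge j_0}v_j,\qquad v_j:=2^{-j}J_j\;K_{d_j}*\sum_{a=1}^{J_j}\omega_{j,a}1_{I_{j,a}},\qquad d_j:=13L_j^2J_j^2.
$$
The function $v_j$ is a real trigonometric polynomial of degree less than $d_j\le13L_j^{4\zeta}$, and $|v_j|\le2^{-j}J_j$. By Bernstein's inequality, its $C^r$ norm is at most $(2\pi d_j)^r2^{-j}J_j$. By summing its Fourier series, its $\mathcal A_h$ norm is at most $2d_je^{2\pi hd_j}2^{-j}J_j$. In either case, our choice of $L_j$ makes the norm in the relevant space at most $C2^{-j/2}$. Hence $v$ is a continuous function of $\omega$ in a compact cube, and its law has compact support.

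Fix any $V_*$ in the space and let $V=V_*+v$. There is a deterministic $\Gamma\ge1$ that bounds the $C^2$ norms of $V$ and of all $V-v_j$.

\begin{lm}\label{lm:level}
Let $\kappa\ge1$, let $j$ be sufficiently large, and put $T=\lfloor L_j^{c_\kappa}\rfloor$ and $N=\lceil4\pi\Gamma2^j\rceil$. Condition on $V_0:=V-v_j$, and let $\mathcal F$ be the family from Proposition \ref{prop:reduction}. For all $k\in[2^j,2^{j+1}]$ and $y\in\T$,
\begin{equation}\label{eq:level}
\sum_{|n|\le N}\P\Big(\max_{f\in\mathcal F}\Delta_n(f)>T^{-3}\Big)\le NL_j^{1-\kappa}.
\end{equation}
Moreover, $U$ is $T^{1/2}$-diffusive whenever $\max_{f\in\mathcal F}\Delta_0(f)\le2T^{-3}$.
\end{lm}

\begin{proof}
We drop the index $j$ from $L,J,d$. We apply Proposition \ref{prop:scale} with
$$
W=e[-kV_0],\qquad\Theta=e[-kv_j],\qquad\xi_a=e[-k2^{-j}J\omega_{j,a}].
$$
Our choice of $N$ gives (a), and $N\ge J$ for large $j$. Since $k2^{-j}J\ge J$, each $\xi_a$ has density at most $1+1/J$. So the joint density is at most $3$.

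A point outside $\mathcal M$ has distance more than $1/(2LJ)$ from the endpoints of its arc. Since $K_d(x)\le1/(4d\|x\|_\T^2)$, the kernel $K_d$ has mass at most $LJ/d$ beyond that distance. As $k2^{-j}J\le2J$, we get
$$
|\Theta-\Phi(\xi)|\le2\pi\cdot2J\cdot LJ/d\le1/L\qquad\text{outside }\mathcal M.
$$
This is (b). The bound \eqref{eq:level} follows by summing over $\mathcal F$, since $|\mathcal F|\le T^5\le L$. Finally, for large $j$ we have $k\ge T^4$ and $\|v_j'\|_\infty\le C2^{-j/2}\le T^{-4}$. So the last claim is Proposition \ref{prop:reduction}.
\end{proof}

\subsection{Proofs of the main results}
The quantities in the definition of diffusive behavior depend continuously on $(V,k,y,\lambda)$. Thus the sets of kicks in the two theorems are Borel. It suffices to show that $V=V_*+v$ belongs to them almost surely.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $\kappa=1+7/\theta$. Then the right side of \eqref{eq:level} is at most $C2^{-6j}$. We keep only the term $n=0$, and take a union bound over a grid of mesh $2^{-2j}$ in $[2^j,2^{j+1}]\times\T$. The grid has at most $C2^{5j}$ points. So, with probability at least $1-C2^{-j}$, we have $\Delta_0(f)\le T^{-3}$ for all $f\in\mathcal F$ at every grid point.

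The function $\mathcal C_0(f)$ is Lipschitz in $k$ with constant $4\pi\Gamma T$. Also, $\|(D_y-D_{y'})\phi\|\le|y-y'|\,\|\phi'\|$, so by \eqref{eq:H1} it is Lipschitz in $y$ with constant $CT^2N$. Passing to the nearest grid point therefore changes it by at most $CT^22^{-j}\le T^{-3}$.

By Lemma \ref{lm:level} and the Borel--Cantelli lemma, almost surely $U$ is $T^{1/2}$-diffusive on all of $[2^j,2^{j+1}]\times\T$ for all large $j$. Since $T^{1/2}\ge k^c$ there with $c=\theta c_\kappa/4$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Take $\kappa=1+3/\theta$. By \eqref{eq:cov}, the value of $\Delta_n(f)$ at $y$ equals the value of $\Delta_0(f)$ at $y+n\alpha$. So all $2N+1$ terms of \eqref{eq:level} have the same integral over $y$. It follows that the set of $(k,y)\in[2^j,2^{j+1}]\times\T$ where $\max_{\mathcal F}\Delta_0(f)>T^{-3}$ has expected relative measure at most $L_j^{1-\kappa}\le Cj^{-3}$.

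By Markov's inequality, this relative measure exceeds $1/j$ with probability at most $Cj^{-2}$. We conclude by Lemma \ref{lm:level} and the Borel--Cantelli lemma, since $T^{1/2}\ge(\log k)^c$ for large $j$ with $c=\theta c_\kappa/4$.
\end{proof}

\section{Outlook: The cosine kick}

Proposition \ref{prop:scale} uses almost nothing about the deterministic factor $W$. The time it reaches is a power of the number of independent phases that the kick can carry. This number is a power of $k$ for $C^r$ kicks and a power of $\log k$ for analytic kicks, which explains the two time scales in our theorems.

The cosine kick carries no such phases. Treating it, or reaching times of order $k^2$, seems to require cancellation coming from $W$ itself. We leave both problems open.

\appendix
\section{Schatten norm inequalities}

Here $q\ge4$ is even. We use H\"older's inequality for Schatten norms, and the pinching inequality $\sum_b\|Q_bXQ_b\|_s^s\le\|X\|_s^s$ for $s\ge1$; see \cite{Simon}.

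\begin{lm}\label{lm:hessian}
Let $X$, $Y$ and finitely many $Y_\nu$ have finite $q$-norm. At $t=0$,
\begin{align*}
\frac d{dt}\|X+tY\|_q^q&\le q\|X\|_q^{q-1}\|Y\|_q,\\
\sum_\nu\frac{d^2}{dt^2}\|X+tY_\nu\|_q^q&\le q^2\|X\|_q^{q-2}\Big(\Big\|\sum_\nu Y_\nu^*Y_\nu\Big\|_{q/2}+\Big\|\sum_\nu Y_\nu Y_\nu^*\Big\|_{q/2}\Big).
\end{align*}
\end{lm}

\begin{proof}
The first bound follows from the triangle inequality. For the second, let $\hat X=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, so that $\Tr\hat X^q=2\|X\|_q^q$. In an eigenbasis of $\hat X$ with eigenvalues $\lambda_m$, Young's inequality gives
$$
\frac{d^2}{dt^2}\Tr(\hat X+t\hat Y)^q\Big|_{t=0}=q\sum_{i=0}^{q-2}\sum_{m,n}\lambda_m^i\lambda_n^{q-2-i}|\hat Y_{mn}|^2\le q^2\Tr(\hat X^{q-2}\hat Y^2).
$$
The last trace equals $\Tr(|X|^{q-2}Y^*Y)+\Tr(|X^*|^{q-2}YY^*)$. We sum over $Y=Y_\nu$ and apply H\"older's inequality.
\end{proof}

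The next lemma uses the notation of Section \ref{sec:words}.

\begin{lm}\label{lm:blocks}
Let $E_\nu=Q_{a(\nu)}E_\nu Q_{a(\nu)}$ be contractions, where each value of $a(\nu)$ occurs at most twice. Let $X,Y$ be bounded operators on $\mathcal K$.
\begin{enumerate}[label=(\roman*)]
\item $\tn X\le\|X\|_q$.
\item $\col(XE_\nu Y)\le\sqrt2\,\tn X\,\|Y\|$ and $\row(XE_\nu Y)\le\sqrt2\,\|X\|\,\tn Y$.
\item Suppose that $\|X\|\le1$ and that each block row and block column of $X$ has at most four non-zero blocks. Then both norms \eqref{eq:col} of the families $(XE_\nu Y)$ and $(YE_\nu X)$ are at most $8\tn Y$.
\end{enumerate}
\end{lm}

\begin{proof}
For (i), we apply the pinching inequality twice:
$$
\sum_{a,b}\|Q_bX^*Q_aXQ_b\|_{q/2}^{q/2}\le\sum_a\|X^*Q_aX\|_{q/2}^{q/2}=\sum_a\|Q_aXX^*Q_a\|_{q/2}^{q/2}\le\|X\|_q^q.
$$

For (ii), let $\Omega_a=\sum_\nu E_\nu^*X^*Q_aXE_\nu$. This operator is block diagonal, and its $i$-th block has $(q/2)$-norm at most $2\|X_{ai}\|_q^2$. By pinching,
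$$
\col(XE_\nu Y)^q=\sum_{a,b}\|Q_bY^*\Omega_aYQ_b\|_{q/2}^{q/2}\le\|Y\|^q\sum_a\|\Omega_a\|_{q/2}^{q/2}\le2^{q/2}\|Y\|^q\tn X^q.
$$
The row bound follows by taking adjoints.

For (iii), the column and the row with entries $(XE_\nu Y)_{ab}$ both have $q$-norm at most
$$
\sum_\nu\|(XE_\nu Y)_{ab}\|_q\le2\sum_{i:\,X_{ai}\ne0}\|Y_{ib}\|_q.
$$
A matrix of zeros and ones with at most four ones in each row and column has norm at most $4$ on $\ell^q$. This proves the claim for $(XE_\nu Y)$. Taking adjoints proves it for $(YE_\nu X)$.
\end{proof}

\end{document}
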